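# On star periods of spherical varieties via asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The star period of an affine spherical variety $X=H\backslash G$ is the trace of Frobenius on the Verdier dual of its period sheaf on $\mathrm{Bun}_G$. Ben-Zvi, Sakellaridis and Venkatesh conjectured that it is an alternating sum of theta series built from the Bernstein asymptotics of $X$. We prove this for split $G$ under a good reduction hypothesis, which excludes only finitely many characteristics for each $X$. The group case is J. Wang's theorem relating the Drinfeld–Wang bilinear form to miraculous duality. We also prove that nearby cycles compute the asymptotics maps. This holds for all boundary degenerations and all unramified sheaves, and $X$ may be singular or non-wavefront.

## 1. Introduction

### 1.1. The goal of this paper

Let $C$ be a smooth projective geometrically connected curve over $k=\mathbb F_q$. Building on [DW] and [Sch], J. Wang [W] computed the trace of Frobenius on $\Delta_*\overline{\mathbb Q}_\ell$, where $\Delta$ is the diagonal of $\mathrm{Bun}_H$ for a split reductive group $H$. The answer is an alternating sum of theta series formed from the asymptotics of the spherical variety $H\backslash(H\times H)$. We show that the same formula holds for general affine spherical varieties.

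Let $G$ be a split reductive group and $X$ an affine spherical $G$-variety, with open orbit $X^\bullet$ and set of spherical roots $\Sigma$. Each $\Theta\subset\Sigma$ determines a *boundary degeneration* $X_\Theta^\bullet$, on which a torus $A_\Theta$ acts by $G$-automorphisms. One has $X^\bullet_\Sigma=X^\bullet$.

The structure theory behind these notions belongs to characteristic $0$. We therefore assume throughout that $X$ is *admissible*, meaning that it has an affine degeneration with the usual properties (Definition 2.1.2). Every affine spherical variety for a split group over a number field is admissible modulo almost every prime. The group case is admissible in all characteristics.

For a place $v$ of $C$, let $F_v\supset\mathfrak o_v$ be the local field and its integers. The asymptotics map $\mathrm{Asymp}_{\Theta,v}$ takes $G(\mathfrak o_v)$-invariant functions on $X^\bullet(F_v)$ to such functions on $X_\Theta^\bullet(F_v)$. It is the unique Hecke-equivariant map that is the identity near infinity. In [SV] it is constructed for wavefront varieties in characteristic $0$. Theorem 4.1.1 constructs it for every admissible $X$. We put $\mathrm{Asymp}_\Theta=\bigotimes_v\mathrm{Asymp}_{\Theta,v}$.

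### 1.2. Motivation from relative Langlands duality

**1.2.1. Theta series.** Let $\mathbb A$ be the adele ring of $k(C)$. For an unramified function $\Phi$ on $X_\Theta^\bullet(\mathbb A)$ with bounded support, set
$$\theta_\Theta(\Phi)(g)=\sum_{y\in X_\Theta^\bullet(k(C))}\Phi(yg),\qquad g\in G(\mathbb A).$$
This is a function on $\mathrm{Bun}_G(k)$.

**1.2.2. The star period.** Suppose that $X=H\backslash G$, and let $\pi:\mathrm{Bun}_H\to\mathrm{Bun}_G$ be the natural map. The period sheaf of [BZSV] is $\pi_!\overline{\mathbb Q}_\ell$. Its trace function is $P_X=\theta_\Sigma(\delta_X)$, where $\delta_X$ is the characteristic function of $\prod_vX(\mathfrak o_v)$. Pairing with $P_X$ is the classical $H$-period.

The *star period* $P_X^*$ is the trace function of the Verdier dual $\pi_*\omega_{\mathrm{Bun}_H}$. Since $\pi$ is not proper, $P^*_X$ cannot be computed from the fibers of $\pi$. The following result is [BZSV, Conjecture 14.8.1] for admissible $X$, with signs written as in [W].

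**Theorem 1.2.3.** *Let $X=H\backslash G$ be an admissible affine spherical variety. Then*
$$P_X^*=q^{-\dim\mathrm{Bun}_H}\sum_{\Theta\subset\Sigma}(-1)^{\dim A_\Theta}\,\theta_\Theta\big(\mathrm{Asymp}_\Theta(\delta_X)\big).$$

For $G=H\times H$ we recover [W, Theorem C.7.2], and hence the geometric description of the invariant bilinear form in [W, Theorem 1.2.4]. We also obtain the following identity, which is predicted in [BZSV, §14.8].

**Corollary 1.2.4.** *If moreover $G$ is semisimple, then $\langle P_X^*,f\rangle=q^{-\dim\mathrm{Bun}_H}\langle P_X,f\rangle$ for every unramified cusp form $f$.*

### 1.3. Nearby cycles and asymptotics

Now let $X$ be any admissible variety, possibly singular. Let $X_\Theta\supset X_\Theta^\bullet$ be the corresponding fiber of the affine degeneration. Let $\mathcal M_\Theta$ be the stack of $G$-bundles with a section of the associated $X_\Theta$-bundle that lies generically in $X_\Theta^\bullet$. A coweight in the interior of the face of the valuation cone orthogonal to $\Theta$ defines a degeneration of $\mathcal M_\Sigma$ to $\mathcal M_\Theta$ over $\mathbb A^1$.

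**Theorem 1.3.1.** *The trace of Frobenius on the nearby cycles of $\mathrm{IC}_{\mathcal M_\Sigma}$ along this degeneration is $\prod_v\mathrm{Asymp}_{\Theta,v}(\Phi^0_v)$, where $\Phi_v^0$ is the IC function of the arc space of $X$.*

Both theorems are cases of Theorem 5.2.1, which also allows arbitrary unramified sheaves at finitely many places.

**1.3.2. Earlier work.** Bezrukavnikov–Kazhdan [BK] and Sakellaridis–Venkatesh predicted that asymptotics should come from nearby cycles; see the introductions of [Sch] and [SW]. Schieder [Sch] proved Sakellaridis' precise conjecture in the group case. Sakellaridis and Wang [SW] treated $\Theta=\emptyset$ for varieties on which a Borel subgroup acts generically freely. These works use Zastava spaces and the Radon transform. Nearby cycles for general $X$ appear earlier in [GN].

For wavefront $X$ and $\Theta=\emptyset$, the exact range in which a function equals its asymptotics was found in [Sak, §5]. In the non-wavefront case, Beuzart-Plessis constructed the asymptotics map for $\Theta=\emptyset$; see [Boi, §1.2.1].

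**1.3.3. The method.** We do not compute either side of Theorem 1.3.1. At antidominant points, a twisted loop rotation contracts a transversal slice. This shows that the two sides, and all their Hecke translates, agree at these points. A second torus action and Verdier specialization then show that the antidominant points generate everything under the Hecke algebra.

Our slices are modeled on those of [BFN]; for symmetric varieties compare [CY]. Using Hecke operators to move functions toward infinity is an idea from [BK] and [SV, §5]. The compactification of $\pi$ follows Drinfeld's strategy in [W, Appendix C]. The affine degeneration is used for a related purpose in [ZW, §2.3].

*Remark 1.3.4.* We do not treat non-split groups, Whittaker twists, level structures, or the characteristics in which $X$ fails to be admissible.

### 1.4. Structure of the paper

Section 2 describes the affine degeneration and the Hecke modules of its fibers. Section 3 defines trace functions of sheaves on loop spaces and states two geometric propositions about them. From these, Section 4 constructs the asymptotics maps and identifies them with nearby cycles. Section 5 proves the global results.

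Appendix A proves the two geometric propositions. Appendix B verifies admissibility.

### 1.5. Conventions

The group $G$ is connected, split and reductive, and it acts on the right. We fix $T\subset B\subset G$. We write $\Lambda,\check\Lambda$ for the coweight and weight lattices of $T$, and $\Lambda_A,\check\Lambda_A$ for those of another torus $A$.

Functions take values in $\overline{\mathbb Q}_\ell$, where $\ell\nmid q$. A sheaf is a bounded constructible $\overline{\mathbb Q}_\ell$-complex, and all functors are derived. We write $\mathrm{tr}(\mathcal F)$ for the trace of geometric Frobenius on $*$-stalks.

The complex $\mathrm{IC}_Y$ is the sum of the intersection complexes of the irreducible components of $Y$, each normalized to be $\overline{\mathbb Q}_\ell$ in degree $0$ generically. It commutes with smooth pullback and with external products.

## 2. Boundary degenerations

In this section we list the properties of the affine degeneration that we use. We then describe the $G(\mathfrak o)$-orbits on its fibers.

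### 2.1. The affine degeneration

**2.1.1.** Let $P=LU$ be a standard parabolic subgroup. Let $l\mapsto\bar l$ be a homomorphism from $L$ to a split torus $A$ such that $T\to A$ is smooth and surjective. Let $\Sigma\subset\check\Lambda_A$ be a linearly independent set of non-negative rational combinations of simple roots. Put
$$S=\operatorname{Spec}k[\mathbb Q_{\ge0}\Sigma\cap\check\Lambda_A].$$

The $A$-orbits on $S$ are indexed by the subsets $\Theta\subset\Sigma$. The orbit indexed by $\Theta$ contains the point $c_\Theta$ at which a character equals $1$ if it lies in $\mathbb Q_{\ge0}\Theta$, and $0$ otherwise. The stabilizer $A_\Theta$ of $c_\Theta$ is the subtorus with coweight lattice $\Theta^\perp$.

**Definition 2.1.2.** An *affine degeneration* consists of an affine variety $\mathcal X$ with commuting actions of $G$ and $A$, a $G$-invariant $A$-equivariant map $p:\mathcal X\to S$, and a map $\mathfrak s:A\times S\to\mathcal X$ over $S$. These must satisfy the following conditions.

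- **(D1)** One has $a\cdot\mathfrak s(\alpha,s)=\mathfrak s(a\alpha,as)$ and $\mathfrak s(\alpha,s)\cdot l=\mathfrak s(\alpha\bar l,s)$. The map $(\alpha,s,u)\mapsto\mathfrak s(\alpha,s)u$ identifies $A\times S\times U$ with an open subvariety $\mathcal X^\circ$.
- **(D2)** There are generators $\chi_1,\dots,\chi_r$ of the group $\check\Lambda_A$ such that the functions $\chi_i(\alpha)$ extend to $f_i\in k[\mathcal X]$, and $\mathcal X^\circ=\{f_1\cdots f_r\ne0\}$.
- **(D3)** For $\mathcal X^\bullet=\mathcal X^\circ\cdot G$, the quotient $\mathcal X^\bullet/A$ is proper.

We put $X_\Theta=p^{-1}(c_\Theta)$, $X_\Theta^\bullet=X_\Theta\cap\mathcal X^\bullet$ and $x_\Theta(\alpha)=\mathfrak s(\alpha,c_\Theta)$. We call $X$ *admissible* if $X=X_\Sigma$ for some affine degeneration, which we then fix.

**2.1.3.** Let $V_i\subset k[\mathcal X]$ be the $G$-module generated by $f_i$. Since $G$ is irreducible, $\mathcal X^\bullet$ is the locus where no $V_i$ vanishes identically. It is covered by the affine open sets $\{v_1\cdots v_r\neq0\}$ with $v_i\in V_i$. Each of these maps $A$-equivariantly to $\mathbb G_m^r$, which has $A$ as a direct factor. Hence $\mathcal X^\bullet$ is an $A$-torsor over a scheme $\mathcal X^\bullet/A$, which is affine over $\prod\mathbb P(V_i^*)$ and so is separated.

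Let $R$ be a discrete valuation ring over $k$ with uniformizer $\varpi$. By (D3),
$$\mathcal X^\bullet(\operatorname{Frac}R)=\bigsqcup_{\lambda\in\Lambda_A}\varpi^\lambda\cdot\mathcal X^\bullet(R).\tag{2.1}$$
The coweight $\lambda=\mathrm{inv}(z)$ of a point $z$ is determined by $\langle\chi_i,\lambda\rangle=\min_{v\in V_i}\operatorname{ord}v(z)$.

By (D1), the map $S\times G\to\mathcal X^\bullet$, $(s,g)\mapsto\mathfrak s(1,s)g$, is smooth and surjective. Thus $\mathcal X^\bullet/G$ is the classifying stack of a smooth affine group scheme over $S$.

### 2.2. Cartan decomposition

Put $\mathcal V_\Theta=\{\lambda\in\Lambda_A:\langle\sigma,\lambda\rangle\le0\text{ for }\sigma\in\Theta\}$. For $\lambda\in\mathcal V_\Theta$ put $\Theta_\lambda=\Theta\cap\lambda^\perp$. The map $\epsilon\mapsto\lambda(\epsilon)^{-1}c_\Theta$ extends to $\mathbb A^1\to S$ and sends $0$ to $c_{\Theta_\lambda}$.

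Let $\mathfrak o=k[[t]]$, $F=k((t))$ and $K=G(\mathfrak o)$. A *monomial* is an element $t^\lambda\alpha_0\in A(F)$ with $\alpha_0\in A(k)$. It is *antidominant* if a positive multiple of $\lambda$ is the image of an antidominant coweight of $T$. Since $T\to A$ is smooth, every element of $A(F)$ is a monomial modulo the image of $T(\mathfrak o)$.

**Lemma 2.2.1.** *The map $\mathrm{inv}$ sends $X_\Theta^\bullet(F)$ to $\mathcal V_\Theta$. Reducing $t^{-\lambda}z$ modulo $t$ gives a bijection from the $K$-orbits with invariant $\lambda$ to the $G(k)$-orbits on $X^\bullet_{\Theta_\lambda}(k)$. Each such $K$-orbit contains a point $x_\Theta(t^\lambda\alpha_0)$ with $\alpha_0\in A(k)$. The same holds over $\bar k$.*

*Proof.* If $\mathrm{inv}(z)=\lambda$, then $t^{-\lambda}c_\Theta\in S(\mathfrak o)$, so $\lambda\in\mathcal V_\Theta$. The map $\mathcal X^\bullet\times G\to\mathcal X^\bullet\times_S\mathcal X^\bullet$ is smooth, so Hensel's lemma gives injectivity.

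Let $y\in X^\bullet_{\Theta_\lambda}(k)$ have stabilizer $H_y$. The open set $\{g:yg\in\mathcal X^\circ\}$ is irreducible and is one $(H_y,B)$-double coset. It is therefore homogeneous under the connected group $H_y^0\times B$, and it has a $k$-point by Lang's theorem. So $yG(k)$ contains some $x_{\Theta_\lambda}(\alpha_0)$. This point is the reduction of $t^{-\lambda}x_\Theta(t^\lambda\alpha_0)$. ∎

### 2.3. Hecke modules

The spherical Hecke algebra $\mathcal H$ acts on $K$-invariant functions on $X_\Theta^\bullet(F)$ by $(h\Phi)(z)=\int h(g)\Phi(zg)\,dg$. Let $\mathsf M_\Theta$ be the span of the evaluation functionals on this space of functions. It is an $\mathcal H$-module, and its linear dual is the space of all $K$-invariant functions. We write $[\alpha]_\Theta$ for evaluation at $x_\Theta(\alpha)$. The group $A_\Theta(F)$ acts on $\mathsf M_\Theta$ by $\mathcal H$-linear automorphisms, and $a[\alpha]_\Theta=[a\alpha]_\Theta$.

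**Lemma 2.3.1.** *There are monomials $\alpha_1,\dots,\alpha_m$ such that, for every $\mu\in\Lambda_A$, the elements $[t^\mu\alpha_j]_\emptyset$ generate $\mathsf M_\emptyset$ over $\mathcal H$.*

*Proof.* We first show that $x=x_\emptyset(1)$ is fixed by the unipotent radical $U_B^-$ of the opposite Borel subgroup. The action $z\mapsto\bar l^{-1}zl$ of $T$ on $X_\emptyset$ sends $xn$ to $xl^{-1}nl$. On $X_\emptyset\cap\mathcal X^\circ$ it is given by $(\alpha,u)\mapsto(\alpha,l^{-1}ul)$. Take a coweight of $T$ for which $n\mapsto l^{-1}nl$ contracts $U_B^-$. It expands $U$, so the only point that it attracts to $x$ is $x$ itself. Hence $xn=x$ for $n\in U_B^-$.

By the Iwasawa decomposition, $\mathcal H$ now acts on $\mathsf M_\emptyset$ through the unnormalized Satake map $\mathcal H\to\overline{\mathbb Q}_\ell[\Lambda]$, with $\Lambda$ acting by translations. This ring map is finite. By Lemma 2.2.1, $\mathsf M_\emptyset$ is finitely generated over $\overline{\mathbb Q}_\ell[\Lambda]$. So finitely many $[\alpha_j]_\emptyset$ generate it over $\mathcal H$. Now apply the automorphism $t^\mu$. ∎

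In particular, the generators may be taken antidominant and as deep as we wish.

## 3. Sheaves on loop spaces

In this section we attach functions to sheaves on the loop space, to their nearby cycles, and to their $*$-extensions.

To treat several places at once, let $k'$ be a finite product of finite extensions of $k$, and put $\mathfrak o=k'[[t]]$ and $F=k'((t))$. Section 2 applies to each factor. The objects $\mathcal H$ and $\mathsf M_\Theta$ now mean tensor products over the factors, and a monomial is a tuple of monomials. All schemes remain defined over $k$.

### 3.1. Charts

Fix a finite-dimensional $G\times A$-stable subspace $\mathbb V\subset k[\mathcal X]$ that contains the $V_i$ and generates the algebra. For a $k$-algebra $R$, put $\mathfrak o_R=(k'\otimes R)[[t]]$ and $F_R=\mathfrak o_R[t^{-1}]$. Let $\mathsf K$ be the group scheme $R\mapsto G(\mathfrak o_R)$.

Let $N$ be a tuple of non-negative integers, one for each factor of $k'$. Define an affine $S$-scheme and a stack by
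$$\mathsf L_N(R)=\{z\in\mathcal X(F_R):\ p(z)\in S(R),\ t^Nv(z)\in\mathfrak o_R\text{ for }v\in\mathbb V\},\qquad\mathcal L_N=\mathsf L_N/\mathsf K .$$
Let $\mathcal L_{N,\Theta}$ be the fiber of $\mathcal L_N$ over $c_\Theta$. For each $n\geq0$, the stack $\mathcal L_N$ maps to the stack of finite type
$$\mathcal J_n=\big(\mathbb V^*\otimes(t^{-N}\mathfrak o/t^n\mathfrak o)\big)\big/G(\mathfrak o/t^{N+n}).$$

Let $y$ be a $k$-point of $\mathcal L_N$ or of $\mathcal L_{N,\Theta}$. A *chart* at $y$ is a pointed scheme $(Y,y_0)$ of finite type, with a map to this stack that sends $y_0$ to $y$ and is formally smooth at $y_0$. Here formal smoothness is tested on Artin local $k$-algebras with residue field $k$. This is a variant of the formal models of [BNS]. Charts exist at all $y\in X_\Theta^\bullet(F)\cap\mathsf L_N(k)$, by §A.2.

**Lemma 3.1.1.** *For every $n$, any two charts at $y$ have a common pointed smooth neighborhood over $S\times\mathcal J_n$.*

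*Proof.* Both charts $Y_1,Y_2$ give versal formal deformations of $y$. Every versal formal object of a predeformation category is a power series extension of a minimal one, and the minimal one is unique up to isomorphism [St]. After multiplying the charts by affine spaces, we may thus assume that their completions are isomorphic over $S\times\mathcal J_n$.

This isomorphism is a formal section of $Y_1\times_{S\times\mathcal J_n}Y_2\to Y_1$. Artin approximation gives a section on an étale neighborhood $Y\to Y_1$ that agrees with it to first order. On completed local rings, $Y\to Y_2$ induces a surjection between isomorphic noetherian rings. So it is étale at the base point. ∎

### 3.2. Trace functions

**Definition 3.2.1.** A *loop sheaf* on $X_\Theta$ is a triple $\mathcal F=(N,\mathcal K,\mathcal G)$, where $\mathcal G$ is a sheaf on some $\mathcal J_n$ and $\mathcal K$ is one of the symbols $\overline{\mathbb Q}_\ell$, $\mathrm{IC}$. For $Y\to\mathcal L_{N,\Theta}$ with $Y$ locally of finite type, put $\mathcal F_Y=\mathcal K_Y\otimes\mathcal G|_Y$.

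For $y\in X^\bullet_\Theta(F)$, put $\Phi_{\mathcal F}(y)=\mathrm{tr}(\mathcal F_Y)(y_0)$, using a chart of $\mathcal L_{N,\Theta}$ at $y$. If $y\notin\mathsf L_N(k)$, put $\Phi_{\mathcal F}(y)=0$. By Lemma 3.1.1 this is a well-defined $K$-invariant function. For $N=0$ and constant $\mathcal G$, it is the characteristic function of the integral points or the IC function of [BNS].

**Lemma 3.2.2.** *Let $k'=k$. The characteristic function of each $K$-orbit on $X_\Theta^\bullet(F)$ is a multiple of some $\Phi_{\mathcal F}$.*

*Proof.* Let the orbit have invariant $\lambda$ and correspond to $y\in X^\bullet_{\Theta_\lambda}(k)$. Consider the condition that $t^{-\lambda}z$ be integral, with reduction in $X^\bullet_{\Theta_\lambda}$. For large $N$ and $n$, it defines a locally closed substack of $\mathcal J_n$, which maps to $X^\bullet_{\Theta_\lambda}/G$.

Take the direct image of $\overline{\mathbb Q}_\ell$ under $H_y^0\backslash G\to X^\bullet_{\Theta_\lambda}$. By Lang's theorem, its trace function is a positive multiple of the characteristic function of $yG(k)$. Let $\mathcal G$ be the extension by zero of its pullback, let $\mathcal K=\overline{\mathbb Q}_\ell$, and apply Lemma 2.2.1. ∎

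### 3.3. Nearby cycles and $*$-extension

**3.3.1.** Let $\mathcal F$ be a loop sheaf on $X_\Theta$. We consider maps $Q^\circ\xrightarrow{j}Q\to S$ and $\tau:Q^\circ\to A$ of two kinds.

- **(a)** For $\nu\in\mathcal V_\Theta$, let $j$ be $\mathbb G_m\hookrightarrow\mathbb A^1$, let $\tau(\epsilon)=\nu(\epsilon)^{-1}$, and let $\mathbb A^1\to S$ be as in §2.2.
- **(b)** For $\Theta=\Sigma$, let $Q=S$, $Q^\circ=A$, $j(a)=ac_\Sigma$ and $\tau=\mathrm{id}$.

In both cases $Q^\circ\to S$ equals $\tau\cdot c_\Theta$. For $Y\to\mathcal L_N$ put $Y^\circ=Y\times_SQ^\circ$. It maps to $\mathcal L_{N,\Theta}$ by $(z,b)\mapsto\tau(b)^{-1}z$, so it carries the sheaf $\mathcal F_{Y^\circ}$.

Fix a lift $\varphi$ of geometric Frobenius to the Galois group of $k((\epsilon))$ that fixes a compatible system of roots $\epsilon^{1/m}$, for $m$ prime to $q$. Frobenius acts on nearby cycles $\Psi$ through $\varphi$.

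Let $(Y,y_0)$ be a chart of $\mathcal L_N$ at $y$. In cases (a) and (b) respectively, define
$$\psi_\nu\mathcal F(y)=\mathrm{tr}(\Psi\mathcal F_{Y^\circ})(y_0)\quad\text{for }y\in X^\bullet_{\Theta_\nu}(F),$$
$$J_{\Theta'}\mathcal F(y)=\mathrm{tr}(j_*\mathcal F_{Y^\circ})(y_0)\quad\text{for }y\in X^\bullet_{\Theta'}(F),\ \Theta'\subset\Sigma .$$
Extend both functions by zero outside $\mathsf L_N(k)$. They are well defined and $K$-invariant by Lemma 3.1.1 and smooth base change.

The next two propositions are proved in Appendix A.

**Proposition 3.3.2.** *Let $\alpha$ be an antidominant monomial and $h\in\mathcal H$. In cases (a) and (b) respectively,*
$$(h\,\psi_\nu\mathcal F)(x_{\Theta_\nu}(\alpha))=(h\Phi_{\mathcal F})(x_\Theta(\alpha)),\tag{3.1}$$
$$(h\,J_{\Theta'}\mathcal F)(x_{\Theta'}(\alpha))=(-1)^{\dim A_{\Theta'}}\sum_{a\in A_{\Theta'}(k)}(h\Phi_{\mathcal F})(x_\Sigma(a\alpha)).\tag{3.2}$$

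**Proposition 3.3.3.** *Let $k'=k$, and let $\alpha=t^\lambda\alpha_0$ be any monomial with $\lambda\in\mathcal V_\Theta$. Then $\psi_\lambda\mathcal F(x_{\Theta_\lambda}(\alpha))=\Phi_{\mathcal F}(x_\Theta(\alpha))$.*

In the second proposition $\alpha$ need not be antidominant, but the direction of degeneration must be $\lambda$ itself.

## 4. Local asymptotics

We now construct the asymptotics maps and identify them with the functions of §3.3.

### 4.1. The asymptotics map

In this subsection $k'=k$.

**Theorem 4.1.1.** *Let $\Theta\subset\Sigma$.*

*(i) The $\mathcal H$-module $\mathsf M_\Theta$ is generated by finitely many $[\alpha]_\Theta$ with $\alpha$ an antidominant monomial.*

*(ii) There is a unique $\mathcal H$-linear map $\mathrm{Asymp}_\Theta$ from $K$-invariant functions on $X^\bullet(F)$ to $K$-invariant functions on $X_\Theta^\bullet(F)$ such that*
$$\mathrm{Asymp}_\Theta(\Phi)(x_\Theta(\alpha))=\Phi(x_\Sigma(\alpha))\tag{4.1}$$
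*whenever $\langle\sigma,\operatorname{ord}\alpha\rangle\ll0$ for all $\sigma\in\Sigma$.*

*(iii) Formula (4.1) holds for all $\alpha\in A(F)$ with $\operatorname{ord}\alpha\in\mathcal V_\Sigma$.*

Part (iii) contains the property that defines the asymptotics map in [SV, §5], in the unramified form of [Sak, §4]. By (ii), no other equivariant map has that property.

*Proof.* Let $\mathsf F$ be the free $\mathcal H$-module on the antidominant monomials. For each $\Theta$, define $\mathrm{ev}_\Theta:\mathsf F\to\mathsf M_\Theta$ by $\alpha\mapsto[\alpha]_\Theta$. Formula (3.1) says that
$$\langle\mathrm{ev}_{\Theta_\nu}(m),\psi_\nu\mathcal F\rangle=\langle\mathrm{ev}_\Theta(m),\Phi_{\mathcal F}\rangle,\qquad m\in\mathsf F.\tag{4.2}$$
Every $\Theta'\subset\Theta$ has the form $\Theta_\nu$. By Lemma 3.2.2, the $\Phi_{\mathcal F}$ separate the elements of $\mathsf M_\Theta$. Hence
$$\ker\mathrm{ev}_{\Theta'}\subset\ker\mathrm{ev}_\Theta\qquad\text{for }\Theta'\subset\Theta.\tag{4.3}$$

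By Lemma 2.3.1, $\mathrm{ev}_\emptyset$ is surjective. So there is an $\mathcal H$-linear map $r_\Theta:\mathsf M_\emptyset\to\mathsf M_\Theta$ with $r_\Theta\,\mathrm{ev}_\emptyset=\mathrm{ev}_\Theta$. It commutes with $t^\mu$ for $\mu\in\Lambda_{A_\Theta}$. Indeed, it suffices to check this on generators $[\alpha]_\emptyset$ so deep that $\alpha$ and $t^\mu\alpha$ are both antidominant, and there it is clear.

We claim that
$$r_\Theta[\alpha]_\emptyset=[\alpha]_\Theta\qquad\text{for all monomials }\alpha=t^\lambda\alpha_0\text{ with }\lambda\in\mathcal V_\Theta.\tag{4.4}$$
Put $\Theta'=\Theta_\lambda$. Then $\lambda$ is a coweight of $A_{\Theta'}$, and $\alpha_0$ is antidominant. Therefore
$$r_{\Theta'}[\alpha]_\emptyset=t^\lambda r_{\Theta'}[\alpha_0]_\emptyset=[\alpha]_{\Theta'}.$$
Applying (4.2) with $\nu=\lambda$, and then Proposition 3.3.3, we get
$$\langle r_\Theta[\alpha]_\emptyset,\Phi_{\mathcal F}\rangle=\psi_\lambda\mathcal F(x_{\Theta'}(\alpha))=\Phi_{\mathcal F}(x_\Theta(\alpha))$$
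for every $\mathcal F$. This proves (4.4).

By (4.4) and Lemma 2.2.1, $r_\Theta$ is surjective. Lemma 2.3.1 now gives (i), with generators as deep as we wish. This also gives the uniqueness in (ii).

Since $\mathrm{ev}_\Theta$ is surjective, (4.3) gives $e_\Theta:\mathsf M_\Theta\to\mathsf M_\Sigma$ with $e_\Theta r_\Theta=r_\Sigma$. Let $\mathrm{Asymp}_\Theta$ be its transpose. Applying (4.4) to $\Theta$ and to $\Sigma$ gives $e_\Theta[\alpha]_\Theta=[\alpha]_\Sigma$ for monomials with $\operatorname{ord}\alpha\in\mathcal V_\Sigma$. A general $\alpha$ differs from a monomial by an element of $T(\mathfrak o)$. This proves (ii) and (iii). ∎

### 4.2. Geometric interpretation

For general $k'$, apply Theorem 4.1.1 to each factor, with that factor as ground field. Let $\mathrm{Asymp}_\Theta$ be the transpose of the tensor product of the maps $e_\Theta$.

**Theorem 4.2.1.** *Let $\mathcal F$ be a loop sheaf on $X$, and let $\nu\in\mathcal V_\Sigma$ satisfy $\Sigma_\nu=\Theta$. Then*
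$$\psi_\nu\mathcal F=\mathrm{Asymp}_\Theta(\Phi_{\mathcal F}),\qquad J_\Theta\mathcal F(y)=(-1)^{\dim A_\Theta}\sum_{a\in A_\Theta(k)}\mathrm{Asymp}_\Theta(\Phi_{\mathcal F})(ay).$$
*In particular, $\mathrm{Asymp}_\Theta(\Phi_{\mathcal F})$ is supported in $\mathsf L_N(k)$.*

*Proof.* By Proposition 3.3.2 and (4.1), the two sides of each identity agree on $h[\alpha]_\Theta$ for $h\in\mathcal H$ and antidominant $\alpha$. These elements span $\mathsf M_\Theta$ by Theorem 4.1.1(i). ∎

## 5. The star period

In this section we compactify $\pi$ and prove the results stated in the introduction.

### 5.1. The global model

**5.1.1.** Choose a uniformizer at each place of $C$, and let $k_v$ denote the residue fields. Fix a finite set $I_0$ of places, possibly empty. Fix a loop sheaf $\mathcal F=(N,\mathcal K,\mathcal G)$ on $X$ for $k'=\prod_{v\in I_0}k_v$. We regard $N$ as a divisor on $C$.

For finite $I\supset I_0$, extending $N$ by zero and pulling back $\mathcal G$ gives a loop sheaf $\mathcal F_I$. Products of charts are charts, so
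$$\Phi_{\mathcal F_I}=\Phi_{\mathcal F}\otimes\bigotimes_{v\in I-I_0}\Phi_v^0 .$$
Here $\Phi_v^0$ is the characteristic function or the IC function of $X(\mathfrak o_v)$, according to $\mathcal K$.

The function $\Phi^0_v$ equals $1$ on $X^\bullet(\mathfrak o_v)$. By (4.1), $\mathrm{Asymp}_{\Theta,v}(\Phi_v^0)$ equals $1$ on $X_\Theta^\bullet(\mathfrak o_v)$. By Theorem 4.2.1 it is supported in $X_\Theta(\mathfrak o_v)$. We may therefore form the adelic functions $\Phi=\Phi_{\mathcal F}\otimes\bigotimes_{v\notin I_0}\Phi_v^0$ and $\mathrm{Asymp}_\Theta(\Phi)$.

**5.1.2.** Let $\mathcal M$ be the stack of pairs $(\mathcal P,z)$, where $\mathcal P$ is a $G$-bundle on $C$ and $z$ is a section of $\mathcal X_{\mathcal P}$ over $C-I_0$. We require that:

- $z$ extends to a section of the vector bundle $\mathbb V^*_{\mathcal P}(N)$;
- $z$ lies generically in $\mathcal X^\bullet$ on each geometric fiber;
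- $p(z)$ is constant along $C$.

The map $\mathcal M\to\mathrm{Bun}_G$ is quasi-affine and of finite type. Let $\mathcal M_\Theta$ be the fiber of $\mathcal M\to S$ over $c_\Theta$, and let $\pi:\mathcal M_\Sigma\to\mathrm{Bun}_G$ be the projection. We write $\mathcal F$ also for the sheaf $\mathcal F_{\mathcal M_\Sigma}$.

Suppose $\mathcal P$ corresponds to $g\in G(\mathbb A)$. The $k$-points of $\mathcal M_\Theta$ over $\mathcal P$ are the $y\in X_\Theta^\bullet(k(C))$ such that $yg$ has poles bounded by $N$. We evaluate adelic functions at such a point by evaluating them at $yg$. Thus $\theta_\Theta(\mathrm{Asymp}_\Theta\Phi)(g)$ is a finite sum over this fiber.

**Lemma 5.1.3.** *Let $y\in\mathcal M(k)$. Let $I\supset I_0$ be a non-empty finite set outside which $y$ lands in $\mathcal X^\bullet$. Then the restriction map $\mathcal M\to\mathcal L_N$ to the formal discs at $I$ is formally smooth at $y$.*

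*Proof.* Let $R_1\to R$ be a small extension of Artin local rings. Suppose we are given a deformation of $y$ over $R$, and a lift of its image to $\mathcal L_N(R_1)$. The lift includes a point of $S(R_1)$.

By §2.1.3, a map to $\mathcal X^\bullet/G$ over $S$ is a torsor under a smooth affine group scheme. On an affine scheme, such a torsor lifts across a square-zero extension, uniquely up to isomorphism. So the deformation lifts over $(C-I)_{R_1}$, and on the punctured discs this lift is isomorphic to the given one. Beauville–Laszlo gluing gives the required point of $\mathcal M(R_1)$. ∎

By Lang's theorem, $y$ lifts to the moduli space with a deep level structure, which is a scheme near that lift. Lemma 5.1.3 shows that this smooth neighborhood of $y$ is a chart.

**Lemma 5.1.4.** *The map $\bar\pi:\mathcal M/A\to\mathrm{Bun}_G$ is representable and proper.*

*Proof.* The torus acts freely on the fibers, so $\bar\pi$ is representable and of finite type. Let $R$ be a discrete valuation ring with uniformizer $\varpi$. Let $\mathcal P$ be a bundle on $C_R$, and let $z$ be a point of $\mathcal M$ over its generic fiber. We must show that $\varpi^{-\lambda}z\in\mathcal M(R)$ for exactly one $\lambda$.

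Apply (2.1) to the strict henselization of $C_R$ at the generic point of the special fiber. There is exactly one $\lambda$ for which $\varpi^{-\lambda}z$ extends over this point with values in $\mathcal X^\bullet$. For this $\lambda$, it is a section of $\mathbb V^*_{\mathcal P}(N)$ outside codimension $2$ on the regular scheme $C_R$. It therefore extends everywhere. The remaining conditions are closed, so they hold by density. ∎

### 5.2. The main theorem

**Theorem 5.2.1.** *Let $\mathcal F$ and $\Phi$ be as in §5.1.*

*(i) Let $\nu\in\mathcal V_\Sigma$ and $\Theta=\Sigma_\nu$. The nearby cycles of $\mathcal F$ along $\mathcal M\times_S\mathbb A^1\to\mathbb A^1$ have trace function $\mathrm{Asymp}_\Theta(\Phi)$ on $\mathcal M_\Theta(k)$.*

*(ii) One has $\mathrm{tr}(\pi_!\mathcal F)=\theta_\Sigma(\Phi)$ and*
$$\mathrm{tr}(\pi_*\mathcal F)=\sum_{\Theta\subset\Sigma}(-1)^{\dim A_\Theta}\,\theta_\Theta\big(\mathrm{Asymp}_\Theta(\Phi)\big).$$

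*Proof.* Let $y\in\mathcal M_\Theta(k)$, and choose $I$ as in Lemma 5.1.3. The trace in (i) is then $\psi_\nu\mathcal F_I(y)$. The factors of $\mathrm{Asymp}_\Theta(\Phi)(y)$ outside $I$ equal $1$. So (i) follows from Theorem 4.2.1. In the same way $\mathrm{tr}(\mathcal F)=\Phi$ on $\mathcal M_\Sigma(k)$, which gives the formula for $\pi_!$.

Factor $\pi$ as $\bar\pi\circ\bar j$, with $\bar j:\mathcal M_\Sigma\to\mathcal M/A$. The base change of $\bar j$ along $\mathcal M\to\mathcal M/A$ is the action map $A\times\mathcal M_\Sigma\to\mathcal M$. This is the map $j:\mathcal M^\circ\to\mathcal M$ of case (b). Lemma 5.1.4, smooth base change and the Grothendieck trace formula give
$$\mathrm{tr}(\pi_*\mathcal F)(\mathcal P)=\frac1{|A(k)|}\sum_{y\in\mathcal M_{\mathcal P}(k)}\mathrm{tr}(j_*\mathcal F_{\mathcal M^\circ})(y),$$
where $\mathcal M_{\mathcal P}$ is the fiber over $\mathcal P$.

The summand is $A(k)$-invariant, and $A(k)$ acts transitively on the $k$-points of each orbit $A/A_\Theta\subset S$. So the expression equals
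$$\sum_{\Theta\subset\Sigma}\frac1{|A_\Theta(k)|}\sum_{y\in\mathcal M_{\Theta,\mathcal P}(k)}\mathrm{tr}(j_*\mathcal F_{\mathcal M^\circ})(y).$$
By Lemma 5.1.3 and Theorem 4.2.1, the term at $y$ is
$$(-1)^{\dim A_\Theta}\sum_{a\in A_\Theta(k)}\mathrm{Asymp}_\Theta(\Phi)(ay).$$
Each $a$ permutes $\mathcal M_{\Theta,\mathcal P}(k)$, so the sum over $a$ cancels the denominator. ∎

*Proof of Theorems 1.2.3 and 1.3.1.* Take $I_0=\emptyset$. Theorem 1.3.1 is part (i) with $\mathcal K=\mathrm{IC}$.

Suppose $X=H\backslash G$. Then $H$ is smooth by §2.1.3, and $H^0$ is reductive because $X$ is affine. So $\mathcal M_\Sigma=\mathrm{Bun}_H$ is smooth of pure dimension $d=(g_C-1)\dim H$, and its dualizing complex is $\overline{\mathbb Q}_\ell(d)[2d]$. Theorem 1.2.3 follows from part (ii). ∎

### 5.3. Cusp forms

Corollary 1.2.4 follows from Theorem 1.2.3 and the next proposition. Indeed $A_\Theta\ne1$ for $\Theta\ne\Sigma$, and if $A_\Sigma\neq1$ then both sides of the corollary vanish.

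**Proposition 5.3.1.** *If $G$ is semisimple and $A_\Theta\ne1$, then $\theta_\Theta(\mathrm{Asymp}_\Theta\Phi)$ is orthogonal to all unramified cusp forms.*

*Proof.* Put $\Phi'=\mathrm{Asymp}_\Theta\Phi$. Choose $v\notin I_0$, a coweight $\mu$ of $A_\Theta$, and $i$ with $\langle\chi_i,\mu\rangle>0$. Let $\mathsf t$ be the operator $(\mathsf t\Phi')(y)=\Phi'(t_v^{-\mu}y)$.

At $v$, this operator is the transpose of an automorphism of the finitely generated $\mathcal H_v$-module $\mathsf M_\Theta$. By Cayley–Hamilton, $\mathsf t^{-1}$ is integral over $\mathcal H_v$. Hence for every $n$ we can write $\Phi'=\sum_{m\ge n}h_m\mathsf t^m\Phi'$, a finite sum with $h_m\in\mathcal H_v$.

All unramified cusp forms are supported on one finite set of bundles [Ha, Theorem 1.2.1]. A non-zero term of $\theta_\Theta(\mathsf t^m\Phi')(\mathcal P)$ gives a non-zero section of $V_{i,\mathcal P}^*(N-mv)$. So $\theta_\Theta(\mathsf t^m\Phi')$ vanishes on that finite set for large $m$. Take $n$ large and move the operators $h_m$ onto the cusp form. ∎

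*Example 5.3.2.* Let $q$ be odd, $G=\mathrm{PGL}_2$ and $X=T\backslash G$. Then $\mathcal X=\{(z,s)\in\mathfrak{sl}_2\times\mathbb A^1:-\det z=s^2\}$. Formula (4.1) and the Hecke operator of the tree show that $\mathrm{Asymp}_{\emptyset,v}(\Phi^0_v)$ equals $1,\,2,\,3-q_v$ at invariants $0,1,2$.

For $C=\mathbb P^1$ and $\mathcal P=\mathcal O(2)\oplus\mathcal O$, Theorem 5.2.1 gives
$$\mathrm{tr}(\pi_*\overline{\mathbb Q}_\ell)(\mathcal P)=2q^3-(q-1)(2q^2+3q+3)=3-q^2.$$
This can be checked directly. The components of $\mathrm{Bun}_T$ of degree $\pm2$ contribute $1$ each. The component of degree $0$ contributes the trace $1-q^2$ on $H^*(\mathbb G_m)\otimes H^*(T\backslash G)$.

## Appendix A. Transversal slices

We prove Propositions 3.3.2 and 3.3.3, using the notation of Section 3. Fix a monomial $\alpha=t^\lambda\alpha_0$. *Loop rotation* is the action $z(t)\mapsto z(t/c)$ of $\mathbb G_m$.

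### A.1. The slice

Let $N'$ be large. For a $k$-algebra $R$ write $R'=k'\otimes R$. Let $Z(R)$ be the set of $z\in\mathsf L_{N'}(R)\cap\mathcal X(R'[t,t^{-1}])$ whose expansion at $t=\infty$ has the form
$$z=\mathfrak s(\alpha a,s)\,u,\qquad a\in A(R'[[t^{-1}]]),\quad u\in U(R'[[t^{-1}]]),\quad a\equiv1,\ u\equiv1\bmod t^{-1}.$$

This form bounds the degree in $t$ of $v(z)$ for $v\in\mathbb V$, so $z$ lies in an affine scheme of finite type. On that scheme the conditions $f_i(z)\in\chi_i(\alpha)(1+t^{-1}R'[t^{-1}])$ are closed. When they hold, $a$ and $u$ are defined by (D2), and the condition on $u$ is closed. Thus $Z$ is an affine $S$-scheme of finite type.

Use characters as coordinates on $A$, and root coordinates on $U$. Then $k[Z]$ is generated over $k[S]$ by finitely many of the coefficients of $t^{-n}$, $n\ge1$, in $a$ and $u$. They give a closed embedding $Z\subset\mathbb E\times S$ with $\mathbb E$ a vector space. The section $s\mapsto\mathfrak s(\alpha,s)$ becomes $0\times S$.

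**Lemma A.1.1.** *For every $s\in S(k)$, the scheme $Z$ is a chart of $\mathcal L_{N'}$ at $(0,s)$.*

*Proof.* Let $R_1\to R$ be a small extension with kernel $\mathfrak j$, and let $z\in Z(R)$ lift $(0,s)$. Since $z$ is a nilpotent deformation of $\mathfrak s(\alpha,s)$, it lies in $\mathcal X^\circ(R'[t,t^{-1}])$. So its coordinates $a,u$ are polynomials in $t^{-1}$.

The map $\mathsf K(R_1)\to\mathsf K(R)$ is surjective. Hence any lift of $z$ to $\mathcal L_{N'}(R_1)$ is represented by some $z_1=\mathfrak s(\alpha a_1,s_1)u_1\in\mathsf L_{N'}(R_1)$ that reduces to $z$.

In the coordinates of $(a_1,u_1)$, centered at $(1,1)$, the non-negative powers of $t$ have coefficients in $\mathfrak j$. The map $\operatorname{Lie}B\to\operatorname{Lie}A\oplus\operatorname{Lie}U$ is surjective. We can therefore remove these terms by acting with an element of $\operatorname{Lie}B\otimes\mathfrak o\otimes\mathfrak j\subset\mathsf K(R_1)$. The result is a Laurent polynomial loop with the same bound on poles, so it lies in $Z(R_1)$. ∎

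### A.2. Hecke correspondences

**A.2.1.** For $k'=k$, let $\mathsf I\subset\mathsf K$ be the Iwahori subgroup. To a reduced word $s_1\cdots s_m\omega$ in the extended affine Weyl group, attach
$$D=\mathsf K\times^{\mathsf I}\mathsf P_{s_1}\times^{\mathsf I}\cdots\times^{\mathsf I}\mathsf P_{s_m}\times^{\mathsf I}\mathsf I\omega\times^{\mathsf I}\mathsf K,$$
where the $\mathsf P_{s}$ are the minimal parahoric subgroups. We also allow $D=\mathsf K$. For general $k'$, take products of Weil restrictions of these schemes.

Multiplication maps $D$ to the loop group, compatibly with $\mathsf K\times\mathsf K$ and with loop rotation. Both $\mathsf K\backslash D$ and $D/\mathsf K$ are smooth and projective. The operators
$$(h_D\Phi)(z)=\sum_{d\in K\backslash D(k)}\Phi(zd^{-1})$$
span $\mathcal H$, by triangularity in the Bruhat order.

Choose $N'$ with $\mathsf L_N\cdot D\subset\mathsf L_{N'}$, and put
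$$W=\{(z,\mathsf Kd)\in Z\times(\mathsf K\backslash D):\ zd^{-1}\in\mathsf L_N\}.$$
The projection $\rho:W\to Z$ is proper. The map $W\to\mathcal L_N$, $(z,d)\mapsto zd^{-1}$, factors as
$$W\to(\mathsf L_N\times^{\mathsf K}D)/\mathsf K\to\mathcal L_N .$$
The first arrow is a base change of $Z\to\mathcal L_{N'}$. The second is smooth with fiber $D/\mathsf K$. By Lemma A.1.1, $W$ is a chart at each of its $k$-points over $0\times S$. Taking $D=\mathsf K$ and using Lemma 2.2.1, we obtain the charts promised in §3.1.

**A.2.2.** Place ourselves in case (a) or (b) of §3.3.1. Regard $\mathcal E=\rho_*\mathcal F_{W^\circ}$ as a sheaf on $\mathbb E\times Q^\circ$, and let $\mathcal E_0$ be its restriction to $0\times Q^\circ$.

We have $\mathcal L_N\times_SQ^\circ\cong\mathcal L_{N,\Theta}\times Q^\circ$, and $Q^\circ$ is smooth. So $W^\circ$ is a chart of $\mathcal L_{N,\Theta}$ at each $k$-point over $0\times Q^\circ$. Proper base change and the trace formula give
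$$\mathrm{tr}(\mathcal E_0)(b)=(h_D\Phi_{\mathcal F})\big(x_\Theta(\tau(b)^{-1}\alpha)\big),\qquad b\in Q^\circ(k).\tag{A.1}$$
In cases (a) and (b) respectively, they also give
$$\mathrm{tr}(\Psi\mathcal E)(0)=(h_D\psi_\nu\mathcal F)(x_{\Theta_\nu}(\alpha)),\qquad\mathrm{tr}(j_*\mathcal E)(0,c_{\Theta'})=(h_DJ_{\Theta'}\mathcal F)(x_{\Theta'}(\alpha)).\tag{A.2}$$

### A.3. Torus actions

**A.3.1.** In both cases $Q^\circ$ is a torus and $\tau$ is a homomorphism. Choose a split torus $T'$ with a homomorphism $(l,b):T'\to T\times Q^\circ$ such that $b$ is surjective and $\bar l=\tau(b)$. In case (a) we take $T'=\mathbb G_m$. Let $T'$ act on $W^\circ$ by
$$(z,d,b')\mapsto(\bar l\,z\,l^{-1},\ dl^{-1},\ bb').\tag{A.3}$$
This action is linear on $\mathbb E$ and leaves the map to $\mathcal L_{N,\Theta}$ invariant. So $\mathcal E_0$ is equivariant for a transitive torus action on $Q^\circ$. Its cohomology sheaves are therefore lisse, and over $\bar k$ they are direct sums of Kummer sheaves.

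Call a sheaf on a $\mathbb G_m$-scheme *monodromic* if, over $\bar k$ and for some positive power of the action, it is a finite iterated extension of equivariant sheaves.

**Lemma A.3.2.** *Let $\mathbb G_m$ act on $W^\circ$ so that $W^\circ\to\mathcal L_{N,\Theta}$ is equivariant for a power of loop rotation. Then $\mathcal F_{W^\circ}$ is monodromic.*

*Proof.* Work over $\bar k$. The complex $\mathcal K_{W^\circ}$ is equivariant. By §2.1.3, the level sets of $\mathrm{inv}$ form a finite $\mathbb G_m$-stable partition of $W^\circ$ into locally closed subsets. By Lemma 2.2.1, each level set maps to a single $\mathsf K$-orbit $O$ in the space of jets, namely that of some $x_\Theta(t^\mu)$. It suffices to show that every $\mathsf K$-equivariant local system on $O$ is equivariant for $\mathsf K\rtimes\mathbb G_m$, for some power of loop rotation.

Let $\kappa$ be a coweight of $T$ that lifts $m\mu$, with $m>0$. The action $z\mapsto z(t/c^m)\kappa(c)$ fixes $x_\Theta(t^\mu)$. It normalizes the stabilizer $\mathsf H\subset\mathsf K$ of the jet of this point, and it acts trivially on $\pi_0(\mathsf H)$. So $\mathsf K\rtimes\mathbb G_m$ acts on the covering $\mathsf H^0\backslash\mathsf K\to O$, commuting with the deck group. Every $\mathsf K$-equivariant local system on $O$ is associated with this covering. ∎

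We use the *contraction principle* (cf. [BFGM, §5]) in the following form. Suppose $\mathbb G_m$ acts linearly on $\mathbb E$ with positive weights, and trivially on $Y$. Then the $*$-pushforward to $Y$ of a monodromic sheaf on $\mathbb E\times Y$ maps isomorphically to its restriction to $0\times Y$.

**Lemma A.3.3.** *Let $\mathbb G_m$ act linearly on $\mathbb E$ with positive weights, and on $\mathbb A^1$ with negative weight. For a monodromic sheaf $\mathcal E$ on $\mathbb E\times\mathbb G_m$, the natural map $(\Psi\mathcal E)_0\to\Psi(\mathcal E|_{0\times\mathbb G_m})$ is an isomorphism.*

*Proof.* We may work over $\bar k$ and assume that $\mathcal E$ is equivariant. Extracting a root of $\epsilon$ does not change nearby cycles, so we may assume that the weight on $\mathbb A^1$ is $-1$.

Let $w_i$ be the weights on $\mathbb E$. The map $(e_i)\mapsto(e_i^{w_i})$ is finite and flat, and it has one point over $0$. The sheaf $\mathcal E$ is a direct summand of the pushforward of its pullback under this map. So we may assume that all $w_i=1$.

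Then $\mathcal E$ is the pullback of $\mathcal E|_{\epsilon=1}$ under $(e,\epsilon)\mapsto\epsilon e$. Thus $\Psi\mathcal E$ is the Verdier specialization of $\mathcal E|_{\epsilon=1}$ at $0\in\mathbb E$. By [V, §8, (SP5)], the stalk of a sheaf at $0$ maps isomorphically to the stalk of its specialization at the vertex. The map in the lemma is a left inverse of this isomorphism. ∎

### A.4. Proofs of the propositions

We first record a consequence of §A.3.1 in case (a). The cohomology sheaves of $\mathcal E_0$ become geometrically constant after adjoining a root $\epsilon^{1/m}$ fixed by $\varphi$. Hence the trace of $\varphi$ on $\Psi\mathcal E_0$ equals $\mathrm{tr}(\mathcal E_0)(1)$. By (A.1) and (A.2), whenever Lemma A.3.3 applies to $\mathcal E$ we obtain
$$(h_D\psi_\nu\mathcal F)(x_{\Theta_\nu}(\alpha))=(h_D\Phi_{\mathcal F})(x_\Theta(\alpha)).\tag{A.4}$$

*Proof of Proposition 3.3.3.* Take $\nu=\lambda$ and $D=\mathsf K$. Let $\mathbb G_m$ act by
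$$(z,\epsilon)\mapsto\big(\lambda(c)\cdot z(t/c),\ \epsilon/c\big).$$
On $Z$ this is $(a,s,u)\mapsto(a(t/c),\lambda(c)s,u(t/c))$. It respects the equation $s=\lambda(\epsilon)^{-1}c_\Theta$. Its weights on $\mathbb E$ are positive, and its weight on $\epsilon$ is $-1$. On the loop $\lambda(\epsilon)z$ it acts by loop rotation. Lemmas A.3.2 and A.3.3 therefore apply, and (A.4) is the assertion. ∎

*Proof of Proposition 3.3.2.* We may take $h=h_D$. Choose $m>0$ and an antidominant $\kappa$ lifting $m\lambda$, with one component for each factor of $k'$. Let $\mathbb G_m$ act trivially on $Q$, and on $W$ by
$$(z,d)\mapsto\big(z(t/c^m)\kappa(c),\ d(t/c^m)\kappa(c)\big).\tag{A.5}$$
The coefficient of $t^{-n}$ in $a$ has weight $mn$. The coefficient of $t^{-n}$ in the root coordinate $u_\beta$ has weight $mn-\langle\beta,\kappa\rangle$. All these weights are positive, because $\kappa$ is antidominant. On $zd^{-1}$ the action is a power of loop rotation.

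*Case (a).* The actions (A.3) and (A.5) commute. Parametrize (A.3) so that its weight on $\epsilon$ is negative, and multiply it by a large power of (A.5). The product satisfies the hypotheses of Lemmas A.3.2 and A.3.3. So (A.4) holds, and this is (3.1).

*Case (b).* The sheaves $\mathcal E$ and $j_*\mathcal E$ are monodromic for (A.5). Let $\mathrm{pr}$ denote projection along $\mathbb E$. The contraction principle gives
$$(j_*\mathcal E)|_{0\times S}\cong\mathrm{pr}_*j_*\mathcal E\cong j_*\mathrm{pr}_*\mathcal E\cong j_*\mathcal E_0 .$$

Choose a splitting $A=A'\times A_{\Theta'}$. Then $c_{\Theta'}$ has an $A$-stable neighborhood $A'\times S'$, where $S'$ is an affine toric variety that a coweight of $A_{\Theta'}$ contracts to a point. A Kummer sheaf on $A$ is an external product for this splitting. A second application of the contraction principle therefore gives
$$(j_*\mathcal E_0)_{c_{\Theta'}}\cong R\Gamma(A_{\Theta',\bar k},\mathcal E_0).$$

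On a torus, a non-trivial Kummer sheaf has $R\Gamma=R\Gamma_c=0$. For the constant sheaf on a split torus of dimension $d$, the traces on $R\Gamma$ and $R\Gamma_c$ are $(1-q)^d$ and $(q-1)^d$. Split each cohomology sheaf of $\mathcal E_0|_{A_{\Theta'}}$ into its geometrically constant part and the rest. We obtain
$$\mathrm{tr}(j_*\mathcal E_0)(c_{\Theta'})=(-1)^{\dim A_{\Theta'}}\sum_{a\in A_{\Theta'}(k)}\mathrm{tr}(\mathcal E_0)(a).$$
Together with (A.1) and (A.2), this is (3.2). ∎

## Appendix B. Existence of the affine degeneration

The construction below is standard; see [GN] and [SV, §2.5]. We check that it has the properties of Definition 2.1.2.

### B.1. Reduction from characteristic zero

**Proposition B.1.1.** *Let $X$ be an affine spherical variety for a split reductive group over a number field $k_0$. Its reduction modulo almost every prime is admissible.*

*Proof.* Write $k_0[X]=\bigoplus_{\chi\in\Gamma}V_\chi$, and let $\check\Lambda_A$ be the lattice generated by the monoid $\Gamma$. Choose highest weight vectors $f_\chi$ multiplicatively.

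Consider the differences $\chi+\chi'-\chi''$ with $V_{\chi''}\subset V_\chi V_{\chi'}$. The cone that they generate is the negative dual of the valuation cone [Kn]. It is spanned by the set $\Sigma$ of spherical roots, which is linearly independent [Br]. Put
$$k_0[\mathcal X]=\bigoplus_{\chi\in\Gamma,\ \gamma\in\mathbb Q_{\ge0}\Sigma\cap\check\Lambda_A}V_\chi\,e^{\chi+\gamma}\ \subset\ k_0[X\times A].$$
The fiber over $c_\Sigma$ is $X$. The open orbits of the other fibers are the boundary degenerations of [SV].

Let the $\chi_i$ generate $\Gamma$. Put $f_i=f_{\chi_i}e^{\chi_i}$ and $f=\prod f_i$, and let $P=LU$ be the stabilizer of the line through $f$. The local structure theorem [BLV] gives $\mathcal X_f\cong Y\times U$, with $Y$ closed and $L\times A$-stable. The $L$-highest weight vectors in $k_0[Y]=k_0[\mathcal X_f]^U$ span $k_0[A\times S]$. Their weights lie in $\check\Lambda_A$, which consists of characters of $L$. Hence $[L,L]$ acts trivially on $Y$, and $Y=A\times S$. This gives (D1) and (D2).

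For (D3), it suffices to verify the valuative criterion for points $x\in X^\bullet(\operatorname{Frac}R)$, since $X^\bullet/A_\Sigma$ is open and dense in $\mathcal X^\bullet/A$. Send $\phi\in k_0[X]$ to the order of the function $g\mapsto\phi(xg)$ along the special fiber of $G_R$. This is a valuation. On $V_\chi-\{0\}$ it equals $\min_{v\in V_\chi}\operatorname{ord}v(x)$. This minimum is therefore additive in $\chi$, so it equals $\langle\chi,\lambda\rangle$ for some $\lambda\in\Lambda_A$.

If $V_{\chi''}\subset V_\chi V_{\chi'}$, then $\langle\chi'',\lambda\rangle\ge\langle\chi+\chi',\lambda\rangle$. Hence $\lambda\in\mathcal V_\Sigma$, and $\varpi^{-\lambda}x\in\mathcal X^\bullet(R)$.

Conditions (D1)–(D3) and the smoothness of $T\to A$ spread out to a dense open subset of the spectrum of the ring of integers of $k_0$. ∎

### B.2. The group case

For $X=H$ and $G=H\times H$, take the base change of the Vinberg semigroup to $S$, as in [W, §C.8]. Conditions (D1) and (D2) describe its big cell. The quotient $\mathcal X^\bullet/A$ is finite over the wonderful compactification of the adjoint group, which gives (D3). These facts hold in every characteristic; see [DG, Appendix D] and the references there.
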